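\documentclass[10pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\ma}{\mathsf{a}}
\newcommand{\mb}{\mathsf{b}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\ii}[2]{\llbracket #1,#2\rrbracket}

\title[Current large deviations for the open ASEP]{Large deviations for the current of the open ASEP:\\ The dynamical phase diagram}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the current through the open asymmetric simple exclusion process (ASEP) with fixed asymmetry and general boundary rates. We determine the limit of its scaled cumulant generating function as the length of the segment tends to infinity, for every value of the counting parameter. This proves the dynamical phase diagram predicted by Bodineau and Derrida, de Gier and Essler, and Lazarescu, including the shock and anti-shock phases. As a consequence, the time-averaged current satisfies a large deviation principle with an explicit rate function, on every time scale much larger than the length of the segment. The main tool is a duality built from the Motzkin path weights that describe the stationary measure. These weights are exponentially close to one away from the axis, and this makes the evolution of exponential moments of the height function linear up to polynomial factors. We combine the duality with a transposition symmetry of the tilted generator and a coupling of four exclusion processes.
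\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Preface}

The open ASEP describes particles that are driven through a finite segment between two reservoirs. Its stationary current takes three different forms, which define the low density, high density and maximal current phases \cite{Lig75,Sas99}. A finer question is how unlikely it is for the system to carry some other current over a long time.

Physicists have given a complete answer for long segments. Bodineau and Derrida \cite{BD06} obtained a rate function by sending the drift to infinity in a weakly asymmetric system. De Gier and Essler \cite{dGE11} derived one of its branches at fixed asymmetry from the Bethe ansatz. The resulting \emph{dynamical phase diagram} is described in full by Lazarescu \cite{Laz15}. It contains two phases that have no counterpart among the three stationary ones. In the first, a current that is too small is sustained by a standing anti-shock. In the second, both reservoirs work harder than usual and a standing shock forms between them. These derivations are not rigorous, and we know of no earlier proof of the diagram, even in the totally asymmetric case.

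In this article we prove the prediction for all boundary rates. Our starting point is an idea of Schmid and Yang \cite{SY26}. They represent the stationary measure by weighted Motzkin paths, and show that the weights change little beyond forcing the path to stay nonnegative. We apply this idea to the dynamics.

\subsection{The open ASEP}

Fix parameters
\begin{equation}\label{eq:rates}
\alpha,\beta>0,\qquad \gamma,\delta\geq0,\qquad 0\leq q<1,\qquad\text{and set}\quad p=1-q.
\end{equation}
We write $\ii{x}{y}=[x,y]\cap\Z$. For $N\geq2$, the open ASEP is the Markov chain $(\eta_t)_{t\geq0}$ on $\{0,1\}^N$ with the following transitions. A particle jumps to a vacant neighboring site at rate $1$ to the right and at rate $q$ to the left. Site $1$ is filled at rate $\alpha$ and emptied at rate $\gamma$. Site $N$ is emptied at rate $\beta$ and filled at rate $\delta$. We use the boundary parameters
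\[
\ma=\phi(\alpha,\gamma),\qquad \mb=\phi(\beta,\delta),\qquad \phi(x,y)=\frac{p-x+y+\sqrt{(p-x+y)^2+4xy}}{2x}.
\]
The \emph{maximal current phase} is the region $\ma,\mb\leq1$.

Let $Q_t$ be the number of particles that have entered at site $1$ by time $t$, minus the number that have left there. Since the chain is finite and irreducible, the limit
\[
\lambda_N(z)=\lim_{t\to\infty}\frac1t\log\E\big[z^{Q_t}\big],\qquad z>0,
\]
exists and does not depend on the initial configuration.

\subsection{Statement of the main results}

For $s\geq0$ and $z>0$, we put
\[
\cE_s(z)=p\left(\frac{z}{z+s}-\frac1{1+s}\right).
\]
We also set $A=\max(\ma,\mb,1)$ and $B=\max(\min(\ma,\mb),1)$, so that $A\geq B\geq1$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:rates}. For every $z>0$, we have $\lim_{N\to\infty}\lambda_N(z)=\Lambda(z)$, where
\begin{equation}\label{eq:Lambda}
\Lambda(z)=\begin{cases}
\cE_{\max(\ma,\mb,\sqrt z)}(z) & \text{if } z\leq1,\\[1mm]
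\cE_A(z) & \text{if } 1\leq z\leq A/B,\\[1mm]
p\Big(\dfrac{2\sqrt z}{\sqrt z+\sqrt{AB}}-\dfrac1{1+A}-\dfrac1{1+B}\Big) & \text{if } A/B\leq z\leq AB,\\[3mm]
p\Big(1-\dfrac1{1+A}-\dfrac1{1+B}+\dfrac14\log\dfrac z{AB}\Big) & \text{if } z\geq AB.
\end{cases}
\end{equation}
\end{theorem}

The branches $\cE_{\ma}$ and $\cE_{\mb}$ are the dynamical low and high density phases. The anti-shock phase is the range $\max(\ma,\mb)\leq\sqrt z\leq1$, where $\Lambda(z)=p(\sqrt z-1)/(\sqrt z+1)$. The third line of \eqref{eq:Lambda} is the shock phase, and the last line is the dynamical maximal current phase.

Next, we state the large deviation principle. For $j\in[0,p/4]$, let $\omega\in[0,1]$ be the solution of $j=p\omega/(1+\omega)^2$, and define
\[
I_s(j)=j\log(s\omega)-p\left(\frac{\omega}{1+\omega}-\frac1{1+s}\right),
\]
where the first term is read as zero when $j=0$.

\begin{theorem}\label{thm:LDP}
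Assume \eqref{eq:rates}, let $t_N/N\to\infty$, and choose any initial configuration for each $N$. Then $Q_{t_N}/t_N$ satisfies a large deviation principle with speed $t_N$ and good rate function $I$. Here $I(j)=\infty$ for $j\notin[0,p/4]$, and otherwise
\[
I(j)=\begin{cases}
I_{\max(\ma,\mb,\omega)}(j) & \text{if } 0\leq\omega\leq1/A,\\
I_A(j) & \text{if } 1/A\leq\omega\leq1/B,\\
I_A(j)+I_B(j) & \text{if } 1/B\leq\omega\leq1.
\end{cases}
\]
\end{theorem}

The function $I$ vanishes only at the typical current $pA/(1+A)^2$. A smaller current is paid for at one place, which is either a boundary or a point of the bulk. A larger current is paid for at each boundary that would not carry it unaided. Currents outside $[0,p/4]$ are superexponentially unlikely, and we do not determine their exact cost.

\subsection{Related work}

For finite $N$, formulas for all cumulants of the current were proposed in \cite{GLMV12}. They were derived further by a matrix ansatz \cite{Laz13} and by a $Q$-operator \cite{LP14}, under assumptions that were not proved there. For diffusive systems, current large deviations belong to macroscopic fluctuation theory; see \cite{BDGJL15}.

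At fixed asymmetry, the rigorous results closest to ours concern systems without reservoirs. For the totally asymmetric process, the cost of anti-shocks was identified by Jensen \cite{Jen00} and Varadhan \cite{Var04}, and the hydrodynamic large deviation principle on $\Z$ was proved by Quastel and Tsai \cite{QT21}. Das and Zhu \cite{DZ22} computed the growth rates of exponential moments of the current for the ASEP on $\Z$ with step initial condition, using an exact formula. Their answer is the anti-shock branch of \eqref{eq:Lambda}. For the open ASEP, estimates on the current were developed in the study of mixing times \cite{GNS23,FS25}. Large deviations of the stationary density profile in the fan region were proved in \cite{HY24}.

\subsection{Overview of the proof ideas}

The core of the proof is the case $z<1$ in the maximal current phase. For $q=0$, the evolution of the height function commutes with taking minima. An exponential moment at a later time is therefore comparable to a linear function of the initial data. For $q>0$, this structure is lost.

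We recover it from the weights in \cite[Definition 2.7]{SY26}, which go back to \cite{ED04,HY24}. Half the sum of two height functions is a bicolored Motzkin path. We show that its weight, with a suitable boundary factor, is a self-duality function for the dynamics. As in \cite[Section 4]{SY26}, we then pass to a generating function in the height and use that a step at height $k$ has weight $1-O(q^k)$. This turns the weight into a random variable that lies within $O(\log N)$ of the minimum of the path. We conclude that exponential moments evolve, up to polynomial factors, by a kernel on $\ii0N$ that is local and symmetric. One explicit eigenvector, available when $\ma\mb=z$, then determines the growth rate.

Transposing the tilted generator sends $(\ma,\mb,z)$ to $(1/\ma,1/\mb,z/(\ma\mb))$, and maps the anti-shock phase to the shock phase. The remaining region is handled by a coupling under which the current is supermodular in $(\alpha,\beta)$.

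Several of these ingredients have precedents. In the bulk, our duality function is of the $q$-Krawtchouk type studied in \cite{CFG21}, and related operators with boundaries appear in \cite{Laz13,LP14}. Proposition~\ref{prop:reversal} is an analogue of skew time reversibility \cite{MQR21} and of color-position symmetry \cite{BB21}; see also \cite{He24} for the half-line. The chain in Definition~\ref{def:Y} is modeled on $q$-rook theory \cite{GR86}. Approximate compatibility of the ASEP on $\Z$ with minima is used in \cite{ACH24}. The product eigenvector is known in the physics literature \cite{Laz15}, and we use it in the manner of \cite{EJS20}. Our coupling is in the spirit of the concavity coupling of Bal\'azs and Sepp\"al\"ainen \cite{BS09}.

\subsection{Outline of the paper}

Section~\ref{sec:prelim} introduces height functions, the transposition symmetry and an upper bound on the current. Section~\ref{sec:duality} proves the duality. Section~\ref{sec:slow} treats $z<1$ in the maximal current phase, and Section~\ref{sec:fast} contains the coupling needed for $z>1$. Section~\ref{sec:proof} proves Theorems~\ref{thm:main} and~\ref{thm:LDP}. A locality estimate is proved in Appendix~\ref{app:local}.

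\section{Preliminaries on the current of the open ASEP}\label{sec:prelim}

\subsection{Height functions}

\begin{definition}
A \emph{height function} is a map $f\colon\ii0N\to\Z$ with increments $\pm1$. It encodes the configuration $\eta$ given by $f(x)-f(x-1)=1-2\eta(x)$. For $x\in\ii0N$, the \emph{up move} and the \emph{down move} at $x$ replace $f(x)$ by
\[
\min_{y\sim x}f(y)+1\qquad\text{and}\qquad\max_{y\sim x}f(y)-1,
\]
respectively, where $y$ runs over the neighbors of $x$ in $\ii0N$. The \emph{height process} $(h^f_t)_{t\geq0}$ starts from $f$ and performs these moves at the rings of independent Poisson clocks. The rates of the up and down clocks are $(\alpha,\gamma)$ at $0$, $(\beta,\delta)$ at $N$, and $(1,q)$ elsewhere.
\end{definition}

The height process encodes the open ASEP, and $Q_t=(h^f_t(0)-f(0))/2$. Every move preserves the pointwise order of height functions and commutes with adding an integer constant. It changes one value by $0$ or $\pm2$, and it preserves the sitewise order of the encoded configurations. In particular, inserting one more up ring raises all later heights by an amount in $[0,2]$, and inserting a down ring lowers them by such an amount.

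The \emph{tilted generator} $M_z$ is obtained from the generator of $(\eta_t)$ by multiplying the off-diagonal entries $\alpha$ and $\gamma$ at site $1$ by $z$ and $z^{-1}$, respectively. Then $\E_\eta[z^{Q_t}\varphi(\eta_t)]=(e^{tM_z}\varphi)(\eta)$, and $\lambda_N(z)$ is the Perron eigenvalue of $M_z$. This eigenvalue is smooth in $z$. The derivative $J_N=\lambda_N'(1)$ is the stationary current, and $Q_t/t\to J_N$ almost surely.

\begin{lemma}\label{lem:basic}
Assume \eqref{eq:rates} and let $z>0$.
\begin{enumerate}
\item For every initial configuration and $t\geq0$, we have $|\log\E[z^{Q_t}]-t\lambda_N(z)|\leq N|\log z|$.
\item The current $J_N$ is nondecreasing in $\alpha$ and $\beta$. The eigenvalue $\lambda_N(z)$ is nondecreasing in $\alpha$ and $\beta$ if $z\geq1$, and nonincreasing if $z\leq1$.
\item Exchanging $(\alpha,\gamma)$ with $(\beta,\delta)$ leaves $\lambda_N(z)$ unchanged.
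\item Increasing both $\gamma$ and $\delta$ by $\varepsilon$ changes $\lambda_N(z)$ by at most $2\varepsilon|z^{-1}-1|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Two height functions that vanish at $0$ differ by at most $2N$, and this persists when both use the same clocks. Hence their currents differ by at most $N$. If the initial law is the normalized left Perron eigenvector of $M_z$, then $\E[z^{Q_t}]=e^{t\lambda_N(z)}$. This gives (1). Statement (2) follows by inserting up rings. For (3), reflect the height function and use that
\begin{equation}\label{eq:anyx}
|h^f_t(x)-f(x)-2Q_t|\leq2N\qquad\text{for all }x\in\ii0N.
\end{equation}
In (4), the new current lies between $Q_t-\Pi$ and $Q_t$. Here $\Pi$ counts the additional rings, so it is Poisson with mean $2\varepsilon t$ and independent of $Q_t$.
\end{proof}

The function $\Lambda(z)$ is continuous in $(\ma,\mb)$, and $(\ma,\mb)$ is continuous in the rates. By Lemma~\ref{lem:basic}(4), it therefore suffices to prove Theorem~\ref{thm:main} for $\gamma,\delta>0$. \emph{We assume this from now on, unless stated otherwise.} Then $\ma,\mb>0$ are characterized by
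\begin{equation}\label{eq:param}
\alpha=\frac p{1+\ma}+\frac\gamma\ma,\qquad \beta=\frac p{1+\mb}+\frac\delta\mb .
\end{equation}
For fixed $\gamma$ and $\delta$, these relations are decreasing bijections of $(0,\infty)$. We write $\lambda_N(\ma,\mb;z)$, and whenever we vary $\ma$ or $\mb$, we do so by changing $\alpha$ or $\beta$. Thus $\lambda_N(\ma,\mb;z)$ is nondecreasing in $\ma$ and $\mb$ for $z\leq1$, and nonincreasing for $z\geq1$.

\subsection{A transposition symmetry}

\begin{lemma}\label{lem:transpose}
The rates $(\alpha',\beta',\gamma',\delta')=(\ma\alpha,\mb\beta,\gamma/\ma,\delta/\mb)$ have boundary parameters $(1/\ma,1/\mb)$. If $\lambda_N^{\mathrm{tr}}$ denotes the eigenvalue for these rates, then
\begin{equation}\label{eq:transpose}
\lambda_N(z)=\lambda_N^{\mathrm{tr}}\Big(\frac z{\ma\mb}\Big)+p\Big(\frac{\mb}{1+\mb}-\frac1{1+\ma}\Big).
\end{equation}
If $\ma\mb=z$, then $\lambda_N(z)=\cE_\ma(z)$, and the Bernoulli product measure with density $\mb/(1+\mb)$ is a left eigenvector of $M_z$ for this eigenvalue.
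\end{lemma}
\begin{proof}
By \eqref{eq:param}, we have
\begin{equation}\label{eq:primes}
\alpha=\frac p{1+\ma}+\gamma',\qquad \alpha'=\frac{p\ma}{1+\ma}+\gamma,\qquad
\beta=\frac p{1+\mb}+\delta',\qquad \beta'=\frac{p\mb}{1+\mb}+\delta .
\end{equation}
The second and fourth identities give the first assertion.

Let $M'$ be the tilted generator for the primed rates and the parameter $z/(\ma\mb)$. Let $\kappa$ be the last term in \eqref{eq:transpose}, and let $|\eta|$ be the number of particles in $\eta$. We claim that
\begin{equation}\label{eq:conjugate}
M_z(1-\zeta,1-\eta)=\mb^{|\zeta|-|\eta|}M'(\eta,\zeta)+\kappa\,\mathbf 1_{\{\eta=\zeta\}}.
\end{equation}
If $\eta\to\zeta$ is a jump to the right or to the left, both sides equal $1$ or $q$, respectively. If it fills site $1$, empties site $1$, empties site $N$ or fills site $N$, both sides equal $\alpha z$, $\gamma/z$, $\beta$ or $\delta$, respectively.

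For the diagonal, let $R(\eta)$ be the total rate of jumps inside the segment. Then
\[
R(1-\eta)-R(\eta)=p\sum_{x=1}^{N-1}(\eta(x+1)-\eta(x))=p(\eta(N)-\eta(1)).
\]
So $-M_z(1-\eta,1-\eta)$ equals
\[
R(\eta)+(\alpha-p)\eta(1)+\gamma(1-\eta(1))+\beta(1-\eta(N))+(\delta+p)\eta(N).
\]
By \eqref{eq:primes}, this is $-M'(\eta,\eta)-p\ma/(1+\ma)+p/(1+\mb)=-M'(\eta,\eta)-\kappa$. This proves \eqref{eq:conjugate}, and hence \eqref{eq:transpose}.

If $\ma\mb=z$, then the rows of $M'$ sum to zero and $\kappa=\cE_\ma(z)$. Multiplying \eqref{eq:conjugate} by $\mb^{-|\zeta|}$ and summing over $\zeta$ shows that $\eta\mapsto\mb^{|\eta|}$ is a left eigenvector with eigenvalue $\kappa$.
\end{proof}

\subsection{An upper bound on the current}

We use one classical fact about the stationary measure \cite{Lig75,Sas99}. The stationary current $J_\ell^*$ of the open ASEP on $\ell$ sites with $\alpha=\beta=1$ and $\gamma=\delta=0$ converges to $p/4$ as $\ell\to\infty$.

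\begin{lemma}\label{lem:speed}
Let $z\geq1$. For all boundary rates, $\limsup_{N\to\infty}\lambda_N(z)\leq\frac p4\log z$. If $\ma,\mb\leq1$, then $J_N\geq p/4$ for all $N$, and $\lambda_N(z)\to\frac p4\log z$.
\end{lemma}
\begin{proof}
Fix $\ell$, and choose $k=\lfloor(N-1)/(\ell+1)\rfloor$ disjoint blocks of $\ell+1$ consecutive positions in $\ii1{N-1}$. On each block, run a height process from the same initial heights and with the same clocks, with two changes at its endpoints: ignore the down clocks, and let the up move look only at the neighbor inside the block. These processes are independent open ASEPs with $\alpha=\beta=1$ and $\gamma=\delta=0$, and each stays above the original height process.

Let $Q_t^{(i)}$ be their currents and $\lambda^*_\ell$ their common eigenvalue. By \eqref{eq:anyx}, we have $Q_t\leq N+Q_t^{(i)}$ for every $i$. Averaging over $i$ and using independence gives
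\[
\lambda_N(z)\leq k\,\lambda_\ell^*(z^{1/k}).
\]
The right side tends to $J_\ell^*\log z$ as $N\to\infty$. Letting $\ell\to\infty$ proves the first assertion.

For $\ma=\mb=1$, Lemma~\ref{lem:transpose} with $z=1$ shows that the uniform measure is stationary, so $J_N=p/4$. By monotonicity, $J_N\geq p/4$ whenever $\ma,\mb\leq1$. Finally, Jensen's inequality gives $\lambda_N(z)\geq J_N\log z$.
\end{proof}

\section{A duality from weighted Motzkin paths}\label{sec:duality}

Throughout this section, we assume that $\theta=\gamma/\alpha\leq1$. By \eqref{eq:param}, this holds whenever $\ma\leq1$. We work with the \emph{one-sided} height process $(h^{\circ,f}_t)_{t\geq0}$, in which both clocks at position $N$ are switched off. For each $f$, it visits only finitely many states. We use the convention $0^0=1$.

\subsection{The duality function}

With $(t;q)_\infty=\prod_{i\geq0}(1-tq^i)$, define
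\[
F(t)=\frac1{(t;q)_\infty(-\theta t;q)_\infty}=\sum_{k\geq0}u(k)t^k,
\]
and set $u(k)=0$ for $k<0$. Then
\begin{equation}\label{eq:Fq}
F(qt)=(1-t)(1+\theta t)F(t).
\end{equation}
Comparing coefficients gives
\begin{equation}\label{eq:urec}
(1-q^{k+1})u(k+1)=(1-\theta)u(k)+\theta u(k-1)\qquad\text{for }k\geq0.
\end{equation}

\begin{definition}\label{def:W}
A \emph{path} is a sequence $\xi=(\xi_0,\dots,\xi_N)$ of integers with increments in $\{-1,0,1\}$. Its weight is zero if $\min\xi<0$, and otherwise
\[
W(\xi)=u(\xi_0)\prod_{x:\ \xi_x=\xi_{x-1}-1}\big(1-q^{\xi_{x-1}}\big).
\]
Two height functions $f,g$ are \emph{compatible} if $f+g$ is even. In this case $(f+g)/2$ is a path.
\end{definition}

Up to factors depending on the endpoints, $W$ is the weight in \cite[Definition 2.7]{SY26} with $\mathsf c=\mathsf d=0$. The two colors of a horizontal step record which of $f$ and $g$ goes up.

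\begin{lemma}\label{lem:duality}
For compatible $f,g$ and every $T\geq0$,
\[
\E\Big[W\Big(\frac{h_T^{\circ,f}+g}2\Big)\Big]=\E\Big[W\Big(\frac{f+h_T^{\circ,g}}2\Big)\Big].
\]
\end{lemma}
\begin{proof}
Since the state spaces are finite, it suffices to show that the generator has the same effect on $W((f+g)/2)$ whether it acts on $f$ or on $g$. We check this separately at each position $x\in\ii0{N-1}$. Write $\xi=(f+g)/2$. We may assume that $\xi$ is nonnegative away from $x$, since otherwise all terms vanish. If $f$ and $g$ have the same increments next to $x$, there is nothing to prove.

Let $x\geq1$, and suppose that one function has a local minimum at $x$ and the other a local maximum. Then $\xi_{x-1}=\xi_x=\xi_{x+1}=k$ for some $k\geq0$. The up move multiplies the weight by $1-q^{k+1}$. The down move multiplies it by $1-q^k$, also when $k=0$. The contributions are $-q^{k+1}W(\xi)$ and $-q\cdot q^kW(\xi)$, which agree.

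Suppose next that one function is monotone through $x$, so that it cannot move there. If the other can move, then $|\xi_{x+1}-\xi_{x-1}|=1$, and the move switches $\xi_x$ between the values $\xi_{x-1}$ and $\xi_{x+1}$. This does not change the weight. So both contributions vanish.

Finally, let $x=0$, and suppose that the first increments of $f$ and $g$ differ. Then $\xi_0=\xi_1=k\geq0$. One function can move up and the other can move down. Apart from a common factor, the contributions are
\[
\alpha\big((1-q^{k+1})u(k+1)-u(k)\big)\qquad\text{and}\qquad\gamma\big(u(k-1)-u(k)\big).
\]
They agree by \eqref{eq:urec}.
\end{proof}

\subsection{A generating function in the height}

\begin{definition}\label{def:Y}
Given a path $\xi$, define a Markov chain $Y_0,\dots,Y_N$ as follows. Set $Y_0=\xi_0$. If the $x$th step of $\xi$ is not a down step, set $Y_x=Y_{x-1}$. If it is a down step from height $s$ and $Y_{x-1}=y$, set
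\[
Y_x=\begin{cases}
y&\text{with probability }1-q^{s-y},\\
y-1&\text{with probability }(1-\theta)q^{s-y},\\
y-2&\text{with probability }\theta q^{s-y}.
\end{cases}
\]
We write $\Y(\xi)=Y_N$. When $\xi$ is random, the chain uses independent randomness.
\end{definition}

The chain must move when $y=s$. By induction, $Y_x\leq\xi_x$ for all $x$, so the probabilities above are well defined.

\begin{lemma}\label{lem:Y}
For every path $\xi$, we have the identity of formal Laurent series
\begin{equation}\label{eq:GF}
\sum_{k\in\Z}t^kW(\xi+k)=F(t)\,\E\big[t^{-\Y(\xi)}\big].
\end{equation}
Moreover, for every $z\in(0,1)$, there is a constant $C$, depending only on $q$ and $z$, such that
\begin{equation}\label{eq:softmin}
z^{\min\xi}\leq\E\big[z^{\Y(\xi)}\big]\leq N^Cz^{\min\xi}.
\end{equation}
\end{lemma}
\begin{proof}
We prove \eqref{eq:GF} by adding the steps of $\xi$ one at a time. For a path without steps, both sides equal $t^{-\xi_0}F(t)$. An up step or a horizontal step changes neither side. A down step from height $s$ multiplies the coefficient of $t^k$ on the left by $1-q^{s+k}$ for $k\geq-s$, and the other coefficients remain zero. For $y\leq s$, this operation sends $t^{-y}F(t)$ to
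\[
t^{-y}\big(F(t)-q^{s-y}F(qt)\big)=F(t)\,t^{-y}\Big(1-q^{s-y}+(1-\theta)q^{s-y}t+\theta q^{s-y}t^2\Big),
\]
by \eqref{eq:Fq}. This is one transition of the chain, and \eqref{eq:GF} follows.

The chain is nonincreasing and $Y_x\leq\xi_x$, so $\Y(\xi)\leq\min\xi$. This gives the lower bound in \eqref{eq:softmin}. For the upper bound, let $d$ be the smallest positive integer with $q^d\leq1/N$, so that $d=O(\log N)$. When the chain first reaches a value at most $\min\xi-d$, that value is at least $\min\xi-d-1$. From then on, each step moves it with conditional probability at most $1/N$, and by at most $2$. Therefore
\[
\E\big[z^{\Y(\xi)}\big]\leq z^{\min\xi-d-1}\big(1+z^{-2}/N\big)^N\leq N^Cz^{\min\xi}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:reversal}
For compatible $f,g$ and every $T\geq0$, the random variables
\[
\Y\Big(\frac{h_T^{\circ,f}+g}2\Big)\qquad\text{and}\qquad\Y\Big(\frac{f+h_T^{\circ,g}}2\Big)
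\]
have the same law.
\end{proposition}
\begin{proof}
Apply Lemma~\ref{lem:duality} to $f$ and $g+2k$, multiply by $t^k$, and sum over $k\in\Z$. By \eqref{eq:GF}, after dividing by $F(t)$, the two random variables have the same generating function.
\end{proof}

\subsection{Linearization of exponential moments}

Fix $z\in(0,1)$. For $x,y\in\ii0N$ and a height function $f$, define
\[
G_T^f(x)=\E\big[z^{h_T^f(x)/2}\big],\qquad K_T(x,y)=G_T^{|\cdot-y|}(x).
\]
We write $G^{\circ,f}_T$ and $K_T^\circ$ for the same quantities in the one-sided process. Since $f\leq f(y)+|\cdot-y|$, monotonicity gives
\begin{equation}\label{eq:easy}
G_T^f(x)\geq K_T(x,y)\,z^{f(y)/2}\qquad\text{for all }x,y,
\end{equation}
for both processes and arbitrary rates. The duality provides a converse.

\begin{proposition}\label{prop:linear}
There is a constant $C$, depending only on $q$ and $z$, such that for all $N\geq2$, $T\geq0$, $x,y\in\ii0N$ and $f$,
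\[
K_T^\circ(x,y)\leq N^CK_T^\circ(y,x)\qquad\text{and}\qquad G_T^{\circ,f}(x)\leq N^C\sum_{w=0}^NK_T^\circ(x,w)\,z^{f(w)/2}.
\]
\end{proposition}
\begin{proof}
The function $g=|\cdot-x|-f(x)$ is compatible with $f$. The minimum of $h_T^{\circ,f}+g$ is attained at $x$ and equals $h_T^{\circ,f}(x)-f(x)$. By Proposition~\ref{prop:reversal} and both bounds in \eqref{eq:softmin},
\[
z^{-f(x)/2}G_T^{\circ,f}(x)\leq N^C\,\E\Big[\max_wz^{(f(w)+h_T^{\circ,g}(w))/2}\Big].
\]
Bounding the maximum by the sum, we obtain
\begin{equation}\label{eq:adjoint}
G_T^{\circ,f}(x)\leq N^C\sum_wK_T^\circ(w,x)\,z^{f(w)/2}.
\end{equation}
Height functions are $1$-Lipschitz, so $K_T^\circ(w,x)z^{|w-y|/2}\leq K_T^\circ(y,x)$. Thus \eqref{eq:adjoint} with $f=|\cdot-y|$ gives the first assertion, after increasing $C$. Inserting the first assertion into \eqref{eq:adjoint} gives the second.
\end{proof}

\section{Slow currents in the maximal current phase}\label{sec:slow}

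In this section, we prove the following case of Theorem~\ref{thm:main}, with a rate of convergence.

\begin{proposition}\label{prop:slow}
Let $\ma,\mb\in(0,1]$ and $z\in(0,1)$, and set $m=\max(\ma,\mb,\sqrt z)$. Then
\[
\lambda_N(z)=\cE_m(z)+O\big(N^{-1/2}\log N\big).
\]
\end{proposition}

We fix $T=\sqrt N$ and drop it from the notation for $G$ and $K$. Constants may depend on $q$, $z$ and the boundary rates, but not on $N$, $x$, $y$ or $f$. We write $X\lesssim X'$ if $X\leq N^CX'$ for such a constant $C$ and all large $N$. The following lemma is proved in Appendix~\ref{app:local}.

\begin{lemma}\label{lem:local}
Consider two height processes with fixed nonnegative boundary rates, and let $G$ and $\widetilde G$ be their exponential moments. Then
\begin{equation}\label{eq:crude}
e^{-CT}z^{f(x)/2}\leq G^f(x)\leq e^{CT}z^{f(x)/2}.
\end{equation}
For large $N$, we have $\frac12\widetilde G^f(x)\leq G^f(x)\leq2\widetilde G^f(x)$ for all $f$ and all $x\in[N/4,3N/4]$. If the two processes have the same rates at position $0$, this holds for all $x\in[0,3N/4]$.
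\end{lemma}

Next, we use the product eigenvector to estimate the kernel.

\begin{lemma}\label{lem:kernel}
Let $s\in[\sqrt z,1]$, and consider a one-sided process whose left boundary parameter is $s$. Set $r=\sqrt z\,(1+s)/(s+z)$. Then $r\leq1$, and for $x\leq3N/4$,
\begin{equation}\label{eq:kernel}
e^{T\cE_s(z)}\lesssim\max_yK^\circ(x,y)\,r^{y-x}\lesssim e^{T\cE_s(z)}.
\end{equation}
Moreover, $K^\circ(x,y)\lesssim e^{T\cE_s(z)}$ for all $x\leq N/2$ and all $y$.
\end{lemma}
\begin{proof}
The inequality $r\leq1$ is equivalent to $(s-\sqrt z)(1-\sqrt z)\geq0$. Consider a two-sided process with the same left rates and right boundary parameter $z/s$. Let $f$ be random, with $f(0)=0$ and independent occupation variables of density $z/(z+s)$. A direct computation gives $\E[z^{f(y)/2}]=r^y$.

Now $z^{h_T^f(x)/2}$ is $z^{Q_T}$ times a function of $\eta_T$. Hence the eigenvector in Lemma~\ref{lem:transpose} gives
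\[
\E\big[G^f(x)\big]=e^{T\cE_s(z)}r^x,
\]
where the expectation is over $f$. For $x\leq3N/4$, Lemma~\ref{lem:local} lets us replace $G^f(x)$ by $G^{\circ,f}(x)$ up to a factor $2$. Averaging \eqref{eq:easy} over $f$ gives the upper bound in \eqref{eq:kernel}. Averaging the second bound of Proposition~\ref{prop:linear} gives the lower bound.

For the last assertion, let $x\leq N/2$. If $y\leq x$, it follows from \eqref{eq:kernel} and $r\leq1$. If $x<y\leq3N/4$, we use $K^\circ(x,y)\lesssim K^\circ(y,x)$ and then apply \eqref{eq:kernel} at $y$. If $y>3N/4$, then $K^\circ(x,y)\leq e^{CT}z^{N/8}$ by \eqref{eq:crude}, and this is smaller than $e^{T\cE_s(z)}$ for large $N$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:slow}]
We treat the two bounds separately.

\medskip
\noindent\textbf{Step 1.} We prove the upper bound. By monotonicity, we may assume that $\ma=\mb=m$. Set $V(f)=\sum_yz^{f(y)/2}$. For $x\leq N/2$, Lemma~\ref{lem:local}, Proposition~\ref{prop:linear} and Lemma~\ref{lem:kernel} give
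\[
G^f(x)\leq2G^{\circ,f}(x)\lesssim e^{T\cE_m(z)}V(f).
\]
The same bound holds for $x\geq N/2$ by reflection. Summing over $x$, we get $\E[V(h^f_T)]\leq N^Ce^{T\cE_m(z)}V(f)$ for all $f$. We iterate this using the Markov property. Since $z^{h(0)/2}\leq V(h)$, it follows that
\[
\lambda_N(z)\leq\cE_m(z)+\frac{C\log N}T.
\]

\medskip
\noindent\textbf{Step 2.} We prove the lower bound. If $\max(\ma,\mb)\geq\sqrt z$, we may assume by reflection that $\ma=m$, and we take $x=0$. Otherwise $m=\sqrt z$, and we take $x=\lfloor N/2\rfloor$. Let $K^\circ$ be the kernel of the one-sided process with left boundary parameter $m$ and the given rate $\gamma$, and apply Lemma~\ref{lem:kernel} with $s=m$.

In the first case $x=0$, and in the second case $r=1$. So $r^{y-x}\leq1$ for all $y$, and \eqref{eq:kernel} provides $y$ with $e^{T\cE_m(z)}\lesssim K^\circ(x,y)$. By Proposition~\ref{prop:linear}, the same bound holds for $K^\circ(y,x)$. By \eqref{eq:crude}, we must have $|x-y|\leq N/8$ for large $N$. Lemma~\ref{lem:local} therefore applies at both $x$ and $y$, and the kernel of the original process satisfies
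\[
K(x,y)K(y,x)\geq N^{-C}e^{2T\cE_m(z)}.
\]
The Markov property and \eqref{eq:easy} give $K_{t+t'}(v,w)\geq K_t(v,v')K_{t'}(v',w)$ for all positions $v,v',w$. Hence
\[
K_{2nT}(x,x)\geq\big(N^{-C}e^{2T\cE_m(z)}\big)^n\qquad\text{for all }n\geq1.
\]
By \eqref{eq:anyx}, the left side grows in $n$ at the exponential rate $2T\lambda_N(z)$. This gives $\lambda_N(z)\geq\cE_m(z)-C(\log N)/T$.
\end{proof}

\section{Fast currents and the influence of an open boundary}\label{sec:fast}

We now show that for $z>1$, a boundary parameter smaller than $1$ may be replaced by $1$.

\begin{proposition}\label{prop:fast}
Let $z>1$, $\ma>0$ and $\mb\in(0,1)$. Then $\lambda_N(\ma,\mb;z)-\lambda_N(\ma,1;z)\to0$ as $N\to\infty$.
\end{proposition}

\subsection{A coupling of four processes}

Fix $\gamma$ and $\delta$, and let $\alpha_-\leq\alpha_+$ and $\beta_-\leq\beta_+$. For signs $\sigma,\tau$, let $h^{\sigma\tau}$ be a height process with rates $\alpha_\sigma$ and $\beta_\tau$. We denote its configuration by $\eta^{\sigma\tau}$ and its current by $Q^{\sigma\tau}$. All four processes start from the same height function.

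\begin{lemma}\label{lem:four}
There is a coupling under which
\[
Q_t^{--}+Q_t^{++}\geq Q_t^{-+}+Q_t^{+-}\qquad\text{for all }t\geq0.
\]
It is built from independent Poisson clocks, each called an up clock or a down clock. The currents $Q^{-+}_t$ and $Q_t^{+-}$ are nondecreasing in the up clocks and nonincreasing in the down clocks.
\end{lemma}
\begin{proof}
At position $0$, all four processes share an up clock of rate $\alpha_-$ and a down clock of rate $\gamma$. An extra up clock of rate $\alpha_+-\alpha_-$ acts only on $h^{+-}$ and $h^{++}$. At position $N$, they share clocks of rates $\beta_-$ and $\delta$, and an extra up clock of rate $\beta_+-\beta_-$ acts only on $h^{-+}$ and $h^{++}$.

At each $x\in\ii1{N-1}$, we place two up clocks of rates $1-q$ and $q$, and a down clock of rate $q$. All processes follow these clocks, with one exception. Call $x$ \emph{special} if $\eta^{-+}$ is empty and $\eta^{+-}$ is full at both sites $x$ and $x+1$. While $x$ is special, $h^{++}$ exchanges the roles of the two clocks of rate $q$. This does not change its law. The asserted monotonicity holds because $h^{-+}$ and $h^{+-}$ use the clocks in the usual way.

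Set $S=h^{--}+h^{++}-h^{-+}-h^{+-}$. We show that every ring preserves the properties
\begin{equation}\label{eq:invariant}
\eta^{-+}\leq\eta^{--}\leq\eta^{+-},\qquad\eta^{-+}\leq\eta^{++}\leq\eta^{+-},\qquad S\geq0 .
\end{equation}
The lemma then follows from $S(0)\geq0$. The inequalities between configurations are preserved by common moves and by the two extra clocks. At the two sites next to a special position, they hold trivially. It remains to check that $S\geq0$ at the position of the ring.

\emph{A bulk position $x$ that is not special.} The configurations $\eta^{-+}$ and $\eta^{+-}$ differ on at most one of the sites $x$ and $x+1$. This remains true after the move, which preserves their order and their particle numbers on these two sites. So after the move, all four configurations agree at one of the two sites. Then $S(x)$ equals $S(x-1)$ or $S(x+1)$, and these values have not changed.

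\emph{A special position $x$.} Neither $h^{-+}$ nor $h^{+-}$ moves, and their sum takes one value $c$ on $\{x-1,x,x+1\}$. The clock of rate $1-q$ can only increase $S(x)$. A clock of rate $q$ makes one of $h^{--},h^{++}$ move up, say $f$, and the other move down, say $g$. Let $y\sim x$ minimize $f$. The new value of $f(x)+g(x)$ is
\[
\min_{w\sim x}f(w)+\max_{w\sim x}g(w)\geq f(y)+g(y)\geq c .
\]

\emph{The boundaries.} After a shared ring, all four configurations agree at the boundary site, so $S(0)=S(1)$ or $S(N)=S(N-1)$, respectively. After an extra ring at $0$, we have
\[
S(0)-S(1)=2\big(\eta^{--}(1)-\eta^{-+}(1)\big)\geq0.
\]
After an extra ring at $N$, we have
\[
S(N)-S(N-1)=2\big(\eta^{+-}(N)-\eta^{--}(N)\big)\geq0.
\]
This proves \eqref{eq:invariant}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:fast}}

By monotonicity, $\lambda_N(\ma,\mb;z)\geq\lambda_N(\ma,1;z)$. For the converse, we apply Lemma~\ref{lem:four}. Let $\alpha_-$ and $\alpha_+$ correspond to the parameters $\ma$ and $\min(\ma,1)$, and let $\beta_-$ and $\beta_+$ correspond to $1$ and $\mb$. We need to compare $Q^{-+}$ with $Q^{--}$.

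Fix $\varepsilon>0$, and define the events
\[
\mathcal G=\big\{Q_t^{+-}\geq(p/4-\varepsilon)t\big\},\qquad\mathcal H=\big\{Q_t^{++}\leq(p/4+\varepsilon)t\big\}.
\]
On $\mathcal G\cap\mathcal H$, we have $Q_t^{--}\geq Q_t^{-+}-2\varepsilon t$. Write $Z=z^{Q_t^{-+}}$. Counting the rings at position $0$ gives
\begin{equation}\label{eq:Zbounds}
\E[Z]\geq e^{-\gamma t},\qquad\E[Z^2]\leq e^{\alpha_-z^2t}.
\end{equation}

\medskip
\noindent\textbf{Step 1.} We bound the contribution of $\mathcal G$. Both boundary parameters of $h^{+-}$ are at most $1$, so its stationary current is at least $p/4$ by Lemma~\ref{lem:speed}. For fixed $N$, we thus have $\Prob(\mathcal G)\geq1/2$ for all large $t$. Both $Z$ and $\mathbf 1_{\mathcal G}$ are nondecreasing in the up clocks and nonincreasing in the down clocks. Harris' inequality for Poisson processes \cite[Theorem 20.4]{LastPenrose} gives
\[
\E[Z\mathbf 1_{\mathcal G}]\geq\tfrac12\E[Z]\qquad\text{for all large }t.
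\]

\medskip
\noindent\textbf{Step 2.} We show that $\mathcal H^c$ is negligible. Set $L=\alpha_-z^2+2\gamma+2$, and choose $w>1$ with $\varepsilon\log w\geq L+1$. By Lemma~\ref{lem:speed}, the eigenvalue of $h^{++}$ at $w$ is at most $\frac p4\log w+1$ for all large $N$. For such $N$, Markov's inequality and Lemma~\ref{lem:basic}(1) give $\Prob(\mathcal H^c)\leq w^Ne^{-Lt}$. By the Cauchy--Schwarz inequality and \eqref{eq:Zbounds},
\[
\E[Z\mathbf 1_{\mathcal H^c}]\leq w^{N/2}e^{-(\gamma+1)t}\leq\tfrac14\E[Z]\qquad\text{for all large }t.
\]

\medskip
Combining the two steps, for each large $N$ and all large $t$ we have
\[
\E\big[z^{Q_t^{--}}\big]\geq z^{-2\varepsilon t}\,\E[Z\mathbf 1_{\mathcal G\cap\mathcal H}]\geq\tfrac14z^{-2\varepsilon t}\,\E[Z].
\]
Hence $\lambda_N(\ma,1;z)\geq\lambda_N(\ma,\mb;z)-2\varepsilon\log z$ for all large $N$. Since $\varepsilon$ was arbitrary, the proposition follows. \qed

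\section{The full phase diagram: Proof of Theorems~\ref{thm:main} and~\ref{thm:LDP}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $z=1$ is trivial. Each step below holds for all $\gamma,\delta>0$, so it may be applied to the transposed rates of Lemma~\ref{lem:transpose}. We write
\[
z'=\frac z{\ma\mb},\qquad\kappa=p\Big(\frac\mb{1+\mb}-\frac1{1+\ma}\Big)=p\Big(1-\frac1{1+\ma}-\frac1{1+\mb}\Big).
\]
We will use the identity
\begin{equation}\label{eq:Eidentity}
\cE_{1/\mb}(z')+\kappa=\cE_\ma(z).
\end{equation}

\medskip
\noindent\textbf{Step 1.} Let $\ma,\mb\leq1$, so that $A=B=1$. The claim is Proposition~\ref{prop:slow} for $z<1$, and Lemma~\ref{lem:speed} for $z>1$.

\medskip
\noindent\textbf{Step 2.} Let $\ma,\mb\geq1$. By reflection, we may assume that $\ma=A$ and $\mb=B$. The transposed system is covered by Step 1, and we apply \eqref{eq:transpose}.

If $z\leq\ma/\mb$, then $\sqrt{z'}\leq1/\mb\leq1$, and the limit is $\cE_{1/\mb}(z')+\kappa=\cE_\ma(z)$. If $\ma/\mb\leq z\leq\ma\mb$, then $1/\mb\leq\sqrt{z'}\leq1$, and the limit is
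\[
p\,\frac{\sqrt{z'}-1}{\sqrt{z'}+1}+\kappa=p\Big(\frac{2\sqrt z}{\sqrt z+\sqrt{\ma\mb}}-\frac1{1+\ma}-\frac1{1+\mb}\Big).
\]
If $z\geq\ma\mb$, the limit is $\frac p4\log z'+\kappa$. In each case, this agrees with \eqref{eq:Lambda}.

\medskip
\noindent\textbf{Step 3.} Let $z>1$, with $\ma$ and $\mb$ arbitrary. By Proposition~\ref{prop:fast} and its reflection, we may replace $\ma$ and $\mb$ by $\max(\ma,1)$ and $\max(\mb,1)$. This changes neither $A$ nor $B$, so the claim follows from Step 2.

\medskip
\noindent\textbf{Step 4.} Up to reflection, only the case $z<1$ and $\ma>1>\mb$ remains. Here $\Lambda(z)=\cE_\ma(z)$.

If $\ma\mb\geq z$, then monotonicity and Lemma~\ref{lem:transpose} give
\[
\cE_\ma(z)=\lambda_N(\ma,z/\ma;z)\leq\lambda_N(\ma,\mb;z)\leq\lambda_N(\ma,1;z).
\]
The right side converges to $\cE_\ma(z)$ by Step 2.

If $\ma\mb<z$, then $1<z'<1/\mb$. For the transposed system, the constants $A$ and $B$ equal $1/\mb$ and $1$, respectively. By Step 3, its eigenvalue at $z'$ converges to $\cE_{1/\mb}(z')$. We conclude by \eqref{eq:transpose} and \eqref{eq:Eidentity}.

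\medskip
This proves the theorem for $\gamma,\delta>0$. The general case follows from Lemma~\ref{lem:basic}(4), as explained in Section~\ref{sec:prelim}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:LDP}]
We return to the general assumption \eqref{eq:rates}. By Lemma~\ref{lem:basic}(1), Theorem~\ref{thm:main} and $t_N/N\to\infty$,
\[
\lim_{N\to\infty}\frac1{t_N}\log\E\big[e^{\mu Q_{t_N}}\big]=\Lambda(e^\mu)\qquad\text{for every }\mu\in\mathbb R.
\]
The function $\Lambda$ is continuous. Differentiating \eqref{eq:Lambda} gives $z\Lambda'(z)=p\omega/(1+\omega)^2$, where, on the four ranges in \eqref{eq:Lambda}, the quantity $\omega$ equals
\[
\frac z{\max(\ma,\mb,\sqrt z)},\qquad\frac zA,\qquad\sqrt{\frac z{AB}},\qquad1,
\]
respectively. These expressions agree at the endpoints of the ranges. So $\mu\mapsto\Lambda(e^\mu)$ is finite and continuously differentiable on $\mathbb R$. By the G\"artner--Ellis theorem \cite[Theorem 2.3.6]{DemboZeitouni}, the large deviation principle holds with the good rate function
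\[
I(j)=\sup_{z>0}\big(j\log z-\Lambda(z)\big).
\]

For $j\in(0,p/4]$, the supremum is attained at $z=\omega\max(\ma,\mb,\omega)$ if $\omega\leq1/A$, at $z=A\omega$ if $1/A\leq\omega\leq1/B$, and at $z=AB\omega^2$ if $\omega\geq1/B$. Substituting gives the stated formula. The value at $j=0$ is obtained as $z\to0$. Finally, $\Lambda$ is bounded near $0$ and grows like $\frac p4\log z$ at infinity. Hence $I(j)=\infty$ for $j\notin[0,p/4]$.
\end{proof}

\appendix
\section{Proof of the locality estimate}\label{app:local}

\begin{proof}[Proof of Lemma~\ref{lem:local}]
The number $\Pi$ of rings at $x$ up to time $T$ is Poisson with mean at most $CT$, and $|h_T^f(x)-f(x)|\leq2\Pi$. Restricting to the event $\{\Pi=0\}$ gives the lower bound in \eqref{eq:crude}. The moment generating function of $\Pi$ gives the upper bound, and also
\begin{equation}\label{eq:second}
\E\big[z^{h_T^f(x)-f(x)}\big]\leq e^{CT}.
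\end{equation}

Let $R=\lfloor N/8\rfloor$. In both cases of the lemma, the two processes have the same rates at all positions within distance $R$ of $x$. We give them the same clocks there. A move at a position depends only on the heights at its neighbors. So if the processes disagree at $x$ at time $T$, then on one of the two sides of $x$, the positions at distances $R,R-1,\dots,1$ must have rung in this order before time $T$. Since $T=\sqrt N$, this event has probability at most $2(CT)^R/R!\leq e^{-N}$ for large $N$. By the Cauchy--Schwarz inequality and \eqref{eq:second},
\[
\big|G^f(x)-\widetilde G^f(x)\big|\leq2e^{CT}e^{-N/2}z^{f(x)/2}.
\]
Comparing this with the lower bound in \eqref{eq:crude} completes the proof.
\end{proof}

\end{document}
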